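\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\math{R}}
\renewcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Simon's $L^2$ problem in the hyperbolic case]{Noncompact complete Riemannian manifolds with absolutely continuous spectrum under an $L^2$ curvature condition. Simon's problem in the hyperbolic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a Cartan--Hadamard manifold of pinched negative curvature, the absolutely continuous spectrum of the Laplacian fills the essential spectrum whenever the radial curvature is $L^2$ close to a constant. No symmetry is assumed, and the exponent $2$ is sharp. We also prove that Simon's $L^2$ conjecture, which fails in Euclidean space, holds in hyperbolic space.
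\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension $n\ge2$ whose sectional curvature satisfies
\begin{equation}\label{pinch}
-a_1^2\le K\le -a^2<0 .
\end{equation}
Fix $o\in M$. We write $r$ for the distance to $o$, $K_{\rm rad}$ for the curvature of the planes containing $\nabla r$, and $\Delta$ for the self-adjoint Laplace--Beltrami operator in $L^2(M)$.

In constant curvature $K_0$, the spectrum of $-\Delta$ is a purely absolutely continuous half-line. This half-line remains the essential spectrum whenever $K_{\rm rad}\to K_0$ \cite{Kum97}, but the spectral type depends on the rate of convergence. Kumura \cite{Kum13} proved absolute continuity for the rate $O(r^{-1-\delta})$. Slower rates have been treated under assumptions on derivatives \cite{IS}, and there are short range criteria based on comparison with a reference metric \cite{HPW,GT}. In the other direction, Jitomirskaya and Liu \cite{JL} embedded singular continuous spectrum at any rate slower than $1/r$. Their manifolds keep their absolutely continuous spectrum, because they are rotationally symmetric and the one-dimensional theory applies. It remains to ask how slowly the curvature of a \emph{general} manifold may converge before the absolutely continuous spectrum can be lost. The following two theorems give the answer.

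\begin{theorem}\label{Thm1}
Let $M$ satisfy \eqref{pinch}, and let $K_0<0$. Suppose $|K_{\rm rad}-K_0|\le\epsilon(r)$ with $\int_0^\infty\epsilon(r)^2dr<\infty$. Then
\begin{enumerate}
\item $\sigma_{\rm ess}(-\Delta)=\sigma_{\rm ac}(-\Delta)=\left[\frac{|K_0|}{4}(n-1)^2,\infty\right)$,
\item the absolutely continuous spectrum has infinite multiplicity at almost every point of this half-line.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thmsharp}
For $n\ge2$ and $K_0<0$, there is a smooth complete metric on $\R^n$ satisfying \eqref{pinch} such that
\begin{enumerate}
\item $|K-K_0|=O\big((1+r)^{-1/2}\big)$,
\item $\sigma_{\rm ac}(-\Delta)=\emptyset$.
\end{enumerate}
\end{theorem}

Thus the rate $r^{-\gamma}$ forces absolutely continuous spectrum exactly when $\gamma>1/2$. Without symmetry or assumptions on derivatives, we know of no earlier result for any $\gamma<1$.

These theorems parallel the theory of Schr\"odinger operators on the half-line. There, square integrable potentials preserve the absolutely continuous spectrum (Deift and Killip \cite{DK}), while potentials of size $x^{-1/2}$ can destroy it \cite{KU,KLS}. In his list of problems \cite{Sim}, Simon conjectured that on $\R^n$, $n\ge2$, the condition
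\begin{equation}\label{simon}
\int_{\R^n}V(x)^2(1+|x|)^{1-n}dx<\infty
\end{equation}
gives absolutely continuous spectrum of infinite multiplicity on $[0,\infty)$. Partial results are surveyed in \cite{DenK,DenS}. Denisov proved the corresponding preservation theorem on the Cayley tree \cite{Den06} (see also \cite{DenK}), where the Green function factors along paths. The conjecture itself was recently disproved by Becker and Yang \cite{BY}. To our knowledge, the same question in hyperbolic space, where there is no such factorization, has been open in every dimension $n\ge 2$.

We treat curvature and potential together. Let $G=G(o,\cdot)$ be the minimal positive Green function of $-\Delta$ with pole at $o$.

\begin{theorem}\label{Thmmain}
Let $M$ satisfy \eqref{pinch}, and suppose that $\Delta r$ tends to a constant $2\rho$ as $r\to\infty$. Let $V\in L^\infty(M)$ be real, and assume
\begin{equation}\label{hyp}
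\int_{r\ge1}\big((\Delta r-2\rho)^2+V^2\big)\,G\,dx<\infty .
\end{equation}
Then
\begin{enumerate}
\item $-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity at almost every point of $[\rho^2,\infty)$,
\item for every nonzero $f\ge0$ in $C_0^\infty(M)$, the density of the absolutely continuous part of the spectral measure of $f$ has a locally integrable logarithm on $(\rho^2,\infty)$.
\end{enumerate}
\end{theorem}

The weight in \eqref{simon} is the reciprocal of the area of a sphere. So the following is the exact counterpart of Simon's conjecture.

\begin{corollary}\label{Cor}
Let $V$ be a bounded real function on $\mathbb H^n$, $n\ge2$, with
\[
\int_{\mathbb H^n}V(x)^2e^{-(n-1)r}dx<\infty .
\]
Then $-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity at almost every point of $\left[\frac{(n-1)^2}{4},\infty\right)$.
\end{corollary}

\begin{remark}
The potential need not tend to zero. The corollary holds on every rank one symmetric space of noncompact type, with $n-1$ replaced by the volume entropy $2\rho$. None of our results asserts that the spectrum is purely absolutely continuous, and \cite{JL} shows that this should not be expected.
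\end{remark}

Our starting point is the mechanism of \cite{JL}. For a metric $dr^2+f(r)^2g_{S^{n-1}}$, separation of variables turns $-\Delta$ into half-line Schr\"odinger operators. Their potentials are tied to the curvature by a Riccati equation. Negative curvature makes this equation stable, so that curvature and potential have the same size, and it makes the angular terms exponentially small. We use the same two facts along each ray separately.

The reduction takes the following form. Let $\tilde r$ be a smooth function equal to $r$ for $r\ge1$, and put
\[
X=\nabla\tilde r,\qquad D=\nabla+\rho X,\qquad h=\dv X-2\rho,\qquad H=-\Delta+V-\rho^2 .
\]
An integration by parts gives, for real $w\in H^1(M)$,
\begin{equation}\label{hardy}
(Hw,w)=\int|Dw|^2+\int Ww^2,\qquad W=V+\rho h+\rho^2(1-|X|^2).
\end{equation}
For $r\ge1$ we have $W=V+\rho(\Delta r-2\rho)$. This function plays the part of the one-dimensional potential of \cite{JL}.

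The proof goes as follows. We average $W$ locally and integrate it along the rays from $o$, which gives a function $\chi$. Since rays converge exponentially as one moves towards $o$, the full gradient of $\chi$ is as small as $W$. This is the step that fails in $\R^n$. We then divide $(H-k^2)^{-1}f$ by the WKB expression $G^{1/2}\exp(ikr-i\chi/2k)$. The quotient is bounded above for complex $k$ by an energy estimate. It is bounded below on average at one imaginary $k$ by the Riccati equation for the logarithm of a positive solution. Subharmonicity in $k$ carries the lower bound to the real axis.

The last step is the entropy method of \cite{DK}, in the local and multidimensional forms due to Killip \cite{Kil} and Denisov \cite{Den04,Den06}. The energy estimate belongs to the family of Combes--Thomas and Agmon estimates \cite{CT,Agm}. Our averages against $G$ resemble the entropy and drift identities for Brownian motion \cite{Kai}. The main work is to obtain the two bounds with matching first order terms.

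In \S2 we set up the spectral analysis. The geometric lemmas and the upper bound are in \S3. We prove Theorem \ref{Thmmain} in \S4, and the remaining statements in \S5.

\section{Spectral analysis at complex energies}

We write $k=\xi+i\eta$. Fix $\kappa_0>0$ with $\kappa_0^2\ge\rho^2+\|V\|_\infty+3$, to be enlarged in \S3, and put $\kappa=3\kappa_0$. For $0<\xi_0\le1$ and $k_1>4\kappa_0$, let
\[
\mathcal R=\{k:\ \eta>0,\ |k|\le k_1,\ \text{and either } |\xi|\ge\xi_0\text{ or }|k|\ge\kappa_0\}.
\]
For $k\in\mathcal R$, either $|\im k^2|\ge2\xi_0\eta$ or $\re k^2\le\inf\sigma(H)-1$. Hence
\begin{equation}\label{apriori}
\|(H-k^2)^{-1}\|\le C/\eta,\qquad k\in\mathcal R .
\end{equation}

Given real $f_1,\dots,f_N\in L^2(M)$, let $\mu=(\mu_{ij})$ be their matrix spectral measure for $H$. Let $\mu'$ be the density of its absolutely continuous part, and let $m(z)=\int(\lambda-z)^{-1}d\mu(\lambda)$.

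\begin{theorem}\label{Thmcrit}
Suppose that for each large integer $T$ there is a function $F_T$, subharmonic near $\mathcal R$, with $F_T(-\bar k)=F_T(k)$. Suppose that, with $C$ independent of $T$,
\begin{itemize}
\item[I:] $F_T(k)\le C+C|\log\eta|$ for $k\in\mathcal R$;
\item[II:] $F_T(k)\le C+\log\det\im m(k^2)$ for $k\in\mathcal R$ with $\xi\ge\xi_0$ and $\eta=\kappa/T$;
\item[III:] $F_T(i\kappa)\ge-C$.
\end{itemize}
Then $\log\det\mu'$ is locally integrable on $(4\xi_0^2,k_1^2)$. In particular, $H$ has absolutely continuous spectrum of multiplicity at least $N$ almost everywhere on this interval.
\end{theorem}

\begin{proof}
Let $\Omega$ be the half-disc $\{\eta>0,\ |k|<k_1\}$ with the rectangle $\{|\xi|\le2\xi_0,\ \eta\le2\kappa_0\}$ removed. Let $\mathfrak h$ be its harmonic measure at $i\kappa$. On $I=(2\xi_0,k_1)$, the density of $\mathfrak h$ is bounded and locally bounded below. The nonreal part of $\partial\Omega$ meets $\R$ at right angles, so $|\log\eta|$ is $\mathfrak h$-integrable on that part.

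The map $k\mapsto k_T=(1-1/T)k+i\kappa/T$ fixes $i\kappa$ and sends $\overline\Omega$ into $\mathcal R$. Also $\im k_T\ge\eta/2$. Apply the sub-mean value inequality to $k\mapsto F_T(k_T)$. By I--III and symmetry,
\[
\int_I\log\det\im m(k_T^2)\,d\mathfrak h(k)\ge-C .
\]
The positive part of the integrand is at most $\operatorname{tr}\im m(k_T^2)$. This is a Poisson integral of a finite measure at height comparable to $1/T$, so its integral over $I$ is bounded in $T$. Hence the integrals of the negative parts are bounded as well.

As $T\to\infty$, $k_T^2\to k^2$ nontangentially, so $\im m(k_T^2)\to\pi\mu'(k^2)$ for almost every $k\in I$. Fatou's lemma gives the first claim. The second follows because the multiplicity at $\lambda$ is at least the rank of $\mu'(\lambda)$.
\end{proof}

Condition I will come from the next inequality. The multiplier has a variable argument, which is what allows $V$ to be large.

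\begin{lemma}\label{Leenergy}
Let $k=|k|e^{i\theta}$, and let $u$ in the domain of $H$ solve $(H-k^2)u=f$. Let $\phi,\alpha$ be real Lipschitz functions with $\sup\phi<\infty$ and $0<\inf\alpha\le\alpha\le\pi/2$. Put $w=e^\phi\sqrt{\sin\alpha}\,|u|$. Then
\begin{equation}\label{energy}
(Hw,w)+\int Uw^2\le\int e^{2\phi}|f||u|,
\end{equation}
where
\[
U=|k|^2\frac{\sin(2\theta-\alpha)}{\sin\alpha}-\frac{|\nabla\phi|^2+\frac14|\nabla\alpha|^2}{\sin^2\alpha}.
\]
\end{lemma}

\begin{proof}
Multiply the equation by $e^{2\phi-i\alpha}\bar u$, integrate by parts, and take minus the imaginary part. Define a complex vector field $\Xi$ by
\[
\overline\Xi=\frac{ie^{-i\alpha}}{\sin\alpha}\Big(\nabla\phi-\frac i2\nabla\alpha\Big).
\]
The left side of the resulting identity is
\[
\int e^{2\phi}\sin\alpha\,\Big(|\nabla u|^2+2\re(\bar u\,\overline\Xi\cdot\nabla u)+\Big(V-\rho^2+|k|^2\frac{\sin(2\theta-\alpha)}{\sin\alpha}\Big)|u|^2\Big).
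\]
Completing the square, this equals
\[
\int e^{2\phi}\sin\alpha\,|\nabla u+\Xi u|^2+\int(V-\rho^2+U)w^2 .
\]
Now $|\nabla u+\Xi u|\ge\big|\nabla|u|+|u|\re\Xi\big|$ and $\re\Xi=\nabla\log(e^\phi\sqrt{\sin\alpha})$. So the first integral is at least $\int|\nabla w|^2$.
\end{proof}

\section{Preparations}

In this section and the next, the hypotheses of Theorem \ref{Thmmain} are in force. We use polar coordinates $(r,\omega)$, with $dx=J(r,\omega)\,dr\,d\omega$.

The following are standard consequences of \eqref{pinch}.
\begin{itemize}
\item Balls of radius at most $1$ have volume comparable to Euclidean balls and satisfy a uniform Poincar\'e inequality. Volume growth is at most exponential.
\item We have $\Delta r\ge a$. In particular $2\rho\ge a$.
\item The Green function $G(y,z)$ is bounded for $d(y,z)\ge1$ and tends to zero as $d(y,z)\to\infty$.
\item If $u>0$ solves $\Delta u=cu$ in $B(x,\frac12)$, then $|\nabla\log u(x)|\le C$, where $C$ depends only on $M$ and $\|c\|_\infty$.
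\end{itemize}

Let $\overline M=M\cup M(\infty)$ be the compactification by the sphere at infinity. We need the following results. The first two are due to Ancona \cite{Anc}, and the third to Anderson \cite{And} and Sullivan \cite{Sul}.

\begin{theorem}\label{Thmanc}
Let $M$ satisfy \eqref{pinch}. Let $c\ge0$ be bounded and measurable, and let $G_c$ be the Green function of $-\Delta+c$.
\begin{itemize}
\item[I:] If $y$ lies on the segment from $x$ to $z$, at distance at least $1$ from both, then $G_c(x,z)\le CG_c(x,y)G_c(y,z)$.
\item[II:] As $x\to\zeta\in M(\infty)$, the ratio $G_c(\cdot,x)/G_c(o,x)$ converges locally uniformly to a minimal positive solution $P(\cdot,\zeta)$. Distinct points give distinct solutions.
\item[III:] Every continuous function on $M(\infty)$ has a continuous extension to $\overline M$ which is harmonic in $M$.
\end{itemize}
\end{theorem}

By uniqueness of the Martin representation, the functions $P(\cdot,\zeta)$ are linearly independent.

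Put $b=-\log G$. Its gradient is bounded outside any neighborhood of $o$.

\begin{lemma}\label{Legreen}
For every measurable $F\ge0$ on $[0,\infty)$,
\begin{equation}\label{radial}
\int_MF(r)\,G\,dx\le a^{-1}\int_0^\infty F(t)\,dt .
\end{equation}
For $r\ge1$ and $t\ge0$ we have $C^{-1}r-C\le b\le Cr$ and
\begin{equation}\label{forward}
(GJ)(r+t,\omega)\le Ce^{at/4}(GJ)(r,\omega).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{radial} we may take $F$ continuous with compact support. Let
\[
p(t)=\int_0^te^{-a(t-s)}F(s)\,ds,\qquad \Phi(r)=\int_r^\infty p(t)\,dt .
\]
Then $\Phi\ge0$ and $-\Delta\Phi=p'+p\Delta r\ge p'+ap=F$. So $\int FG\le\Phi(0)$, which is \eqref{radial}.

Choose $R$ so that $|\Delta r-2\rho|\le a/8$ for $r\ge R$. The function
\[
S(r)=\int_r^\infty\exp\big(-(2\rho-a/8)(t-R)_+\big)\,dt
\]
is superharmonic on $M$ and comparable to $e^{-(2\rho-a/8)r}$. The maximum principle outside $B(y,1)$ gives
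\[
G(y,z)\le CS(r(z))/S(r(y)),\qquad d(y,z)\ge1 .
\]
With $y=o$ this is the lower bound on $b$. The upper bound follows from the bound on $\nabla b$. By I of Theorem \ref{Thmanc} when $t\ge1$, and by the bound on $\nabla b$ when $t\le1$,
\[
G(r+t,\omega)\le Ce^{-(2\rho-a/8)t}G(r,\omega).
\]
Since $\partial_r\log J=\Delta r$, we also have $J(r+t,\omega)\le Ce^{(2\rho+a/8)t}J(r,\omega)$. This proves \eqref{forward}.
\end{proof}

For a function $F$ on $M$, define its primitive along rays by
\[
\I F(r,\omega)=\int_0^rF(t,\omega)\,dt .
\]
Let $\nabla^\perp$ be the part of the gradient orthogonal to $\nabla r$. A Jacobi field along a ray, normal to it and vanishing at $o$, is at time $t\le r$ at most $e^{-a(r-t)}$ times as long as at time $r$. Hence, for Lipschitz $F$ and almost everywhere,
\begin{equation}\label{contract}
\partial_r\I F=F,\qquad|\nabla^\perp\I F|(r,\omega)\le\int_0^re^{-a(r-t)}|\nabla F|(t,\omega)\,dt .
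\end{equation}

The next two lemmas will be applied to $Z=W$ and to $Z=h$.

\begin{lemma}\label{Lemaj}
Let $Z$ be a bounded real function with $\int Z^2G<\infty$. There is a Lipschitz function $q=q_Z$, with $0<q^2\le\frac12$ and $\int q^2G<\infty$, such that
\begin{equation}\label{maj}
|\nabla q|\le Cq,\qquad\partial_r(q^2)\ge-\frac a2q^2,\qquad\int_{B(x,1)}Z^2\le Cq(x)^2 .
\end{equation}
If $Z\to0$ at infinity, then $q\to0$ at infinity.
\end{lemma}

\begin{proof}
Let $F(x)=\int e^{-\Gamma d(x,y)}Z(y)^2dy$, with $\Gamma$ large. Then $F$ is bounded, $|\nabla F|\le\Gamma F$, and $\int_{B(x,1)}Z^2\le CF(x)$. The logarithm of $\min(G,1)$ is Lipschitz, and volume growth is at most exponential. So, for large $\Gamma$,
\[
\int e^{-\Gamma d(x,y)}\min(G(x),1)\,dx\le CG(y).
\]
As $G$ is integrable on the bounded set $\{G>1\}$, we get $\int FG<\infty$.

With a small constant $c>0$, define
\[
q(r,\omega)^2=c\,e^{-ar/2}+c\int_0^re^{-a(r-t)/2}F(t,\omega)\,dt .
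\]
Then $\partial_r(q^2)=cF-\frac a2q^2$. We have $F\le Cq^2$, because $|\nabla F|\le\Gamma F$ and $F$ is bounded. The Jacobi field estimate gives $|\nabla^\perp(q^2)|\le\Gamma q^2$. This proves \eqref{maj}.

The first term of $q^2$ and the part $t\le1$ of the integral are $O(e^{-ar/2})$, so they are integrable against $G$ by \eqref{radial}. By Fubini's theorem and \eqref{forward}, the part $t\ge1$ contributes at most $C\int FG$. The last assertion is immediate from the definitions.
\end{proof}

\begin{lemma}\label{Lesmooth}
Let $Z$ and $q$ be as above, and let $\delta_0=\min(1,\frac1{2\rho})$. There is a Lipschitz function $\widetilde Z$ with $|\widetilde Z|+|\nabla\widetilde Z|\le Cq$ such that, for real $w\in H^1(M)$,
\begin{equation}\label{smooth}
\Big|\int(Z-\widetilde Z)w^2\Big|\le\delta_0\int|Dw|^2+C\int q^2w^2 .
\end{equation}
Moreover,
\begin{equation}\label{grad}
|\nabla\I\widetilde Z|\le Cq,\qquad|\nabla\I(q^2)|\le Cq^2 .
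\end{equation}
\end{lemma}

\begin{proof}
Put $v=e^{\rho\tilde r}w$ and $d\mathfrak m=e^{-2\rho\tilde r}dx$, so that $\int|Dw|^2=\int|\nabla v|^2d\mathfrak m$. Let $\tau\le1/4$. Take a maximal $\tau$-separated set $\{x_j\}$, and let $B_j=B(x_j,2\tau)$. The overlap of these balls is bounded independently of $\tau$. Choose a partition of unity $\{p_j\}$ subordinate to them, with $p_j\ge c$ on $B(x_j,\tau)$ and $|\nabla p_j|\le C/\tau$. Define
\[
Z_j=\frac{\int p_jZ\,d\mathfrak m}{\int p_j\,d\mathfrak m},\qquad\widetilde Z=\sum_jZ_jp_j .
\]
By \eqref{maj}, $|\widetilde Z|+|\nabla\widetilde Z|\le C_\tau q$.

Let $c_j$ be the $\mathfrak m$-mean of $v$ on $B_j$. Since $\int p_j(Z-Z_j)\,d\mathfrak m=0$,
\[
\int(Z-\widetilde Z)w^2=\sum_j\int p_j(Z-Z_j)\big((v-c_j)^2+2c_j(v-c_j)\big)d\mathfrak m .
\]
The absolute value of the $j$th term is at most
\[
(2\|Z\|_\infty+1)\int_{B_j}(v-c_j)^2d\mathfrak m+c_j^2\int_{B_j}Z^2d\mathfrak m .
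\]
By the Poincar\'e inequality, the first part is at most $C\tau^2\int_{B_j}|\nabla v|^2d\mathfrak m$. By the Cauchy--Schwarz inequality and \eqref{maj}, the second is at most $C_\tau\int_{B_j}q^2v^2d\mathfrak m$. Summing over $j$ and fixing a small $\tau$ gives \eqref{smooth}.

Finally, \eqref{maj} implies $q(t,\omega)^2\le e^{a(r-t)/2}q(r,\omega)^2$ for $t\le r$. So \eqref{grad} follows from \eqref{contract}.
\end{proof}

From now on,
\[
q=q_W,\qquad\chi=\I\widetilde W,\qquad\Lambda=\I(q^2).
\]
By \eqref{hardy} and \eqref{smooth},
\begin{equation}\label{formbound}
(Hw,w)\ge\int(\widetilde W-Cq^2)w^2 .
\end{equation}

\begin{theorem}\label{Thmupper}
If $\kappa_0$ is large enough, depending only on $M$ and $V$, the following holds. For any $\xi_0$, $k_1$ and real $f\in C_0^\infty(M)$, there is $C$ such that $u_k=(H-k^2)^{-1}f$ satisfies
\begin{equation}\label{upper}
\frac1T\int|u_k|^2\exp\Big(2\eta r+\frac{\eta\chi}{|k|^2}-C\Lambda-\frac{Cr}T\Big)dx\le\frac C{\eta^2}
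\end{equation}
for all $k\in\mathcal R$ and $T\ge2$.
\end{theorem}

\begin{proof}
Since $u_{-\bar k}=\overline{u_k}$, we may assume $k=|k|e^{i\theta}$ with $0<\theta\le\pi/2$. Let $q_T^2=q^2+1/T$. Then $q\le q_T\le1$, and $q_T$ satisfies \eqref{maj} with constants independent of $T$. For $0<\delta\le1\le L$, to be chosen, put
\[
\beta=(1+Lq_T^2)^{-\delta},\qquad\gamma=1-\beta,\qquad s=\frac{Lq_T^2}{1+Lq_T^2},
\]
\[
\alpha=\beta\theta,\qquad\phi=|k|\,\I F,\qquad F=\Big(\beta+\frac{\widetilde W}{2|k|^2}\Big)\sin\alpha .
\]
Until $\delta$ and $L$ are chosen, all constants depend only on $M$ and $V$. We have
\[
\delta s\le\gamma\le Lq_T^2,\qquad|\nabla\beta|\le C\delta s\beta,\qquad\beta\sin\theta\le\sin\alpha\le\beta\theta\le\frac\pi2\beta\sin\theta .
\]
It follows that
\[
|\nabla\alpha|\le C\delta s\sin\alpha,\qquad|\nabla F|\le C\theta\beta\big(\delta s+|k|^{-2}q_T\big).
\]

Move from $(r,\omega)$ back to $(t,\omega)$, $t\le r$. Then $s$ and $q_T$ increase by a factor at most $e^{a(r-t)/2}$. If $\delta$ is small, $\beta$ increases by a factor at most $e^{a(r-t)/4}$. So \eqref{contract} gives
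\[
|\nabla^\perp\phi|\le C|k|\big(\delta s+|k|^{-2}q_T\big)\sin\alpha .
\]
Next,
\[
\frac{(\partial_r\phi)^2}{\sin^2\alpha}=|k|^2\beta^2+\beta\widetilde W+\frac{\widetilde W^2}{4|k|^2},
\]
and
\[
\frac{\sin(2\theta-\alpha)}{\sin\alpha}=1+\frac{2\cos\theta\,\sin(\gamma\theta)}{\sin\alpha}\ge1+\frac{\gamma\cos\theta}{\beta}.
\]
Let $U$ be as in Lemma \ref{Leenergy}, and let $U_*=U+\widetilde W-Cq^2$ with the constant of \eqref{formbound}. Using $1-\beta^2\ge\gamma$ and $\delta^2s^2\le\delta\gamma$, we obtain
\begin{equation}\label{Ustar}
U_*\ge|k|^2\gamma\Big(1+\frac{\cos\theta}\beta\Big)-C_1\Big(\gamma q_T+(1+|k|^{-2})q_T^2\Big)-C_1(1+|k|^2)\delta\gamma .
\end{equation}

We now fix the parameters. Take $\kappa_0^2\ge20C_1$. Take $\delta$ so small that $C_1(1+\xi_0^{-2})\delta\le1/4$. As $|k|\ge\xi_0$ on $\mathcal R$, the last term of \eqref{Ustar} is then at most $|k|^2\gamma/4$ in size. Choose $0<\varepsilon\le1$ with
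\[
C_1\big(\sqrt\varepsilon+(1+\xi_0^{-2})\varepsilon\big)\le\xi_0^2,
\]
and then $L$ with $(1+L)^\delta\ge1+1/\varepsilon$. Both $\gamma$ and $\gamma/\beta$ are concave functions of $q_T^2\in[0,1]$ that vanish at $0$. Therefore
\[
q_T^2\le2\gamma,\qquad q_T^2\le\varepsilon\gamma/\beta,\qquad q_T\le\sqrt\varepsilon/\beta .
\]
If $|k|\ge\kappa_0$, the middle term of \eqref{Ustar} is at most $5C_1\gamma\le|k|^2\gamma/4$ in size. If $\xi\ge\xi_0$, it is at most $\xi_0^2\gamma/\beta\le|k|^2\gamma\cos\theta/\beta$. In both cases
\[
U_*\ge\frac{|k|^2\gamma}2\ge\frac{\xi_0^2}{4T}.
\]

Apply Lemma \ref{Leenergy} with $\min(\phi,R)$ in place of $\phi$. This truncation can only increase $U$. Use \eqref{formbound} and let $R\to\infty$. Since $\sin\alpha\ge c\eta$, and $\phi$ is uniformly bounded on the support of $f$, we get from \eqref{apriori}
\[
\frac\eta T\int e^{2\phi}|u_k|^2\le C\|u_k\|\le\frac C\eta .
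\]
Finally, $\beta\eta\le|k|\sin\alpha\le\eta$ and $\gamma\le Lq_T^2$, so
\[
\Big|\phi-\eta r-\frac{\eta\chi}{2|k|^2}\Big|\le C\,\I(q_T^2)=C\Big(\Lambda+\frac rT\Big).
\]
This proves \eqref{upper}.
\end{proof}

\section{Proof of Theorem \ref{Thmmain}}

Fix $\kappa_0$ as in Theorem \ref{Thmupper}, and fix a nonzero $f_0\ge0$ in $C_0^\infty(M)$. In this section $T$ is large, and all constants are independent of $T$.

We first define the averages. Let $\vartheta$ be a smooth nonincreasing function on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta_0:M\to[0,1]$ be smooth, equal to $0$ on $\{r\le1\}\cup\operatorname{supp}f_0$ and to $1$ outside a compact set. Put
\[
w_T=\vartheta_0\,\vartheta(b/T)\sqrt G,\qquad\av F=\int Fw_T^2\,dx,
\]
\[
d\nu_T=-\frac1T(\vartheta^2)'(b/T)\,|\nabla b|^2G\,dx .
\]
By Green's formula on $\{b<t\}$ and the coarea formula, $\int F\,d\nu_T=F(o)$ for every harmonic function $F$ on $M$. In particular $\nu_T$ is a probability measure. By Lemma \ref{Legreen},
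\begin{equation}\label{nu}
d\nu_T\le CT^{-1}G\,dx,\qquad C^{-1}T\le r\le CT\ \text{ on }\operatorname{supp}\nu_T .
\end{equation}

Away from $o$ we have $\dv(G\nabla b)=0$. Integrating by parts, for each fixed locally Lipschitz $F$,
\begin{equation}\label{id1}
\int F\,d\nu_T=\av{\nabla F\cdot\nabla b}+O(1).
\end{equation}
The error is a fixed integral over $\operatorname{supp}\nabla\vartheta_0$. If $\nabla F$ is bounded and $\Delta F$ is locally integrable, another integration by parts gives
\begin{equation}\label{id2}
\av{\Delta F}=\av{\nabla F\cdot\nabla b}+O(1).
\end{equation}
Here we used $\int|\nabla\vartheta(b/T)|\,G\le C$, which follows from \eqref{radial}.

Define
\[
Y=\nabla b-2\rho\nabla r,\qquad Y_r=Y\cdot\nabla r,\qquad\mathcal D_T=\av{|Y|^2}.
\]
Taking $F=r$ in \eqref{id1} and \eqref{id2}, we find
\begin{equation}\label{id3}
\int r\,d\nu_T=\av{2\rho+Y_r}+O(1),\qquad\av h=\av{Y_r}+O(1).
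\end{equation}
Let $Z=W$ or $Z=h$. By \eqref{id1} and \eqref{grad},
\begin{equation}\label{id4}
\int\I(q_Z^2)\,d\nu_T\le C,
\end{equation}
and
\[
\int\I\widetilde Z\,d\nu_T=2\rho\av{\widetilde Z}+O\big(1+\sqrt{\mathcal D_T}\big).
\]
Also $Dw_T=-\frac12Yw_T+\sqrt G\,\nabla(\vartheta_0\vartheta(b/T))$, so $\int|Dw_T|^2\le\frac12\mathcal D_T+C$. Applying \eqref{smooth} to $w_T$, we conclude that
\begin{equation}\label{id5}
\Big|\int\I\widetilde Z\,d\nu_T-2\rho\av Z\Big|\le\frac12\mathcal D_T+C\sqrt{\mathcal D_T}+C .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{Thmmain}]
We use the fact that $\mathcal D_T\le C$, which is Lemma \ref{LeD} below. For real $f\in C_0^\infty(M)$ define the amplitude
\[
A_f(k)=G^{-1/2}\exp\Big(-ikr+\frac{i\chi}{2k}\Big)(H-k^2)^{-1}f .
\]
The exponential has modulus $\exp(\eta r+\eta\chi/2|k|^2)$. So Theorem \ref{Thmupper} and \eqref{nu} give
\begin{equation}\label{Aupper}
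\int|A_f(k)|^2e^{-C\Lambda}d\nu_T\le C\eta^{-2},\qquad k\in\mathcal R .
\end{equation}

\smallskip
\emph{Step 1. A lower bound at $k=i\kappa$.}
The function $u_0=(H+\kappa^2)^{-1}f_0$ is positive. The function $\psi=-\log u_0$ has bounded gradient. Off the support of $f_0$ it solves the Riccati equation
\[
\Delta\psi=|\nabla\psi|^2-(V-\rho^2+\kappa^2).
\]
Let $\varphi=\psi-b/2$. Then $|\nabla\psi|^2-\nabla\psi\cdot\nabla b=|\nabla\varphi|^2-\frac14|\nabla b|^2$, and
\[
\tfrac14|\nabla b|^2=\rho^2+\rho Y_r+\tfrac14|Y|^2 .
\]
Hence \eqref{id2}, \eqref{id3} and Lemma \ref{LeD} give
\[
\av{|\nabla\varphi|^2}=\av{\kappa^2+V+\rho Y_r}+O(1)=\av{\kappa^2+W}+O(1).
\]
Now use \eqref{id1} and the inequality $\nabla\varphi\cdot\nabla b\le\frac\rho\kappa|\nabla\varphi|^2+\frac\kappa{4\rho}|\nabla b|^2$. We obtain
\[
\int\varphi\,d\nu_T\le\kappa\av{2\rho+Y_r}+\frac\rho\kappa\av W+C\le\int\Big(\kappa r+\frac\chi{2\kappa}\Big)d\nu_T+C,
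\]
where the last step uses \eqref{id3} and \eqref{id5}.

Write $A_0=A_{f_0}(i\kappa)=\exp(-\varphi+\kappa r+\chi/2\kappa)$. We have shown that $\int\log A_0\,d\nu_T\ge-C$. On the other hand, $\log^+A_0\le A_0^2e^{-C\Lambda}+C\Lambda$. By \eqref{Aupper} and \eqref{id4}, it follows that $\int|\log A_0|\,d\nu_T\le C$. Chebyshev's inequality and \eqref{id4} now give, for every $\ell>0$,
\begin{equation}\label{good}
\nu_T(M\setminus E_\ell)\le C/\ell,\qquad E_\ell=\{\Lambda\le\ell,\ A_0\ge e^{-\ell}\}.
\end{equation}

\smallskip
\emph{Step 2. The choice of sources.}
Fix $N$ and distinct points $\zeta_1,\dots,\zeta_N\in M(\infty)$. Apply II of Theorem \ref{Thmanc} with $c=V-\rho^2+\kappa^2$. For any $f\in C_0^\infty(M)$,
\[
\frac{A_f(i\kappa)}{A_0}(x)\longrightarrow\frac{\int fP(\cdot,\zeta_l)}{\int f_0P(\cdot,\zeta_l)}\qquad\text{as }x\to\zeta_l .
\]
By linear independence, there are real $f_1,\dots,f_N\in C_0^\infty(M)$ for which the limit corresponding to $f_j$ and $\zeta_l$ is $\delta_{jl}$. Choose a neighborhood $O_l$ of $\zeta_l$ in $\overline M$ such that, for all $j$,
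\begin{equation}\label{near}
\big|A_{f_j}(i\kappa)/A_0-\delta_{jl}\big|\le\frac1{2N}\qquad\text{on }O_l\cap M .
\end{equation}

Let $\Theta:\overline M\to[0,1]$ be continuous and supported in $O_l$, with $\Theta(\zeta_l)=1$. Let $\widehat\Theta$ be the harmonic function with the same boundary values. Then $\Theta-\widehat\Theta\to0$ at infinity, so $\int\Theta\,d\nu_T\to\widehat\Theta(o)$. This number is positive by the maximum principle. Thus there is $c_0>0$ with $\nu_T(O_l)\ge c_0$ for all $l$ and all large $T$. By \eqref{good}, we can fix $\ell$ so that
\begin{equation}\label{mass}
\nu_T(O_l\cap E_\ell)\ge c_0/2 .
\end{equation}

\smallskip
\emph{Step 3. Conclusion.}
Let $\Gamma_T(k)$ be the Gram matrix of $A_{f_1}(k),\dots,A_{f_N}(k)$ in $L^2(E_\ell,\nu_T)$, and let
\[
F_T(k)=\log\det\Gamma_T(k)=\log\|A_{f_1}(k)\wedge\dots\wedge A_{f_N}(k)\|^2 .
\]
Since $\nu_T$ has compact support, the wedge product is holomorphic near $\mathcal R$. So $F_T$ is subharmonic there. It is symmetric because $A_f(-\bar k)=\overline{A_f(k)}$. We check the three conditions of Theorem \ref{Thmcrit}.

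Condition I follows from \eqref{Aupper} and Hadamard's inequality, since $\Lambda\le\ell$ on $E_\ell$.

For II, let $\xi\ge\xi_0$ and $\eta=\kappa/T$. On the support of $\nu_T$ we have $r+|\chi|\le CT$, so the exponential in $A_f(k)$ is bounded. By \eqref{nu}, for every linear combination $f$ of the $f_j$,
\[
\int|A_f(k)|^2d\nu_T\le\frac CT\|(H-k^2)^{-1}f\|^2=\frac C{T\im k^2}\im\big((H-k^2)^{-1}f,f\big).
\]
As $T\im k^2\ge2\xi_0\kappa$, this gives $\Gamma_T(k)\le C\im m(k^2)$, and II follows.

For III, let $f=\sum c_jf_j$ and choose $l$ with $|c_l|$ maximal. By \eqref{near}, $|A_f(i\kappa)|\ge\frac12|c_l|e^{-\ell}$ on $O_l\cap E_\ell$. By \eqref{mass}, the smallest eigenvalue of $\Gamma_T(i\kappa)$ is bounded below uniformly in $T$.

Theorem \ref{Thmcrit} therefore applies. Since $N$, $\xi_0$ and $k_1$ are arbitrary, this proves (1). For (2), run Step 3 with $N=1$, $f_1=f_0$ and $O_1=\overline M$.
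\end{proof}

It remains to show that $G$ follows the radial direction in the mean square.

\begin{lemma}\label{LeD}
$\mathcal D_T$ is bounded as $T\to\infty$.
\end{lemma}

\begin{proof}
Write $q_0=q_h$. Since $h\to0$ at infinity, so do $q_0$ and $\widetilde h$. For a constant $L>0$, put
\[
S=2\rho\tilde r+\I\widetilde h+L\,\I(q_0^2)+\frac rT,\qquad w=e^{-S/2}.
\]
The sphere of radius $r$ has area $e^{2\rho r+o(r)}$, while $S=(2\rho+1/T)r+o(r)$. So $w\in H^1(M)$, and $\int\dv(w^2X)=0$. For $r\ge1$,
\[
\dv(w^2X)=\big(h-\widetilde h-Lq_0^2-T^{-1}\big)w^2 .
\]
On any fixed compact set, $w$ and $\nabla w$ are bounded uniformly in $T$. Moreover $Dw=-\frac12w\nabla(S-2\rho\tilde r)$. Using \eqref{smooth} and \eqref{grad}, we get
\begin{align*}
\int\big(Lq_0^2+T^{-1}\big)w^2&\le C_L+\int(h-\widetilde h)w^2\\
&\le C_L+\int\big(C_2q_0^2+C_2L^2q_0^4+T^{-2}\big)w^2,
\end{align*}
with $C_2$ independent of $L$. Take $L=C_2+1$. Then $C_2L^2q_0^2\le1$ outside a compact set, and we obtain $\int e^{-S}dx\le CT$. By Jensen's inequality and \eqref{nu},
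\[
\int(b-S)\,d\nu_T\le\log\int e^{-S}G^{-1}d\nu_T\le C .
\]
The terms $L\I(q_0^2)$ and $r/T$ have bounded $\nu_T$-means, by \eqref{id4} and \eqref{nu}. So \eqref{id5} gives
\[
\int(b-2\rho r)\,d\nu_T\le2\rho\av h+\frac12\mathcal D_T+C\sqrt{\mathcal D_T}+C .
\]
By \eqref{id1} and \eqref{id3}, the left side equals
\[
\av{Y\cdot\nabla b}+O(1)=\mathcal D_T+2\rho\av h+O(1).
\]
Thus $\frac12\mathcal D_T\le C\sqrt{\mathcal D_T}+C$. Each $\mathcal D_T$ is finite, so the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{Thm1} and \ref{Thmsharp} and of Corollary \ref{Cor}}

By scaling we may take $K_0=-1$. Let $\rho=(n-1)/2$.

\begin{proof}[\bf Proof of Theorem \ref{Thm1}]
Along a ray from $o$, let $\mathcal S\ge0$ be the shape operator of the geodesic spheres. Let $\mathcal K$ be the curvature operator $R(\cdot,\nabla r)\nabla r$ on the normal space. The Riccati equation $\mathcal S'+\mathcal S^2+\mathcal K=0$ can be written as
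\[
(\mathcal S-1)'+(\mathcal S+1)(\mathcal S-1)=-(\mathcal K+1).
\]
In the Hilbert--Schmidt norm this gives $\|\mathcal S-1\|'\le-\|\mathcal S-1\|+\sqrt n\,\epsilon$. Hence, for $r\ge1$,
\[
|\Delta r-2\rho|\le Ce^{-r}+C\int_1^re^{-(r-t)}\epsilon(t)\,dt .
\]
The right side is square integrable and tends to zero. By \eqref{radial}, whose proof uses only \eqref{pinch}, condition \eqref{hyp} holds with $V=0$. So Theorem \ref{Thmmain} applies. Since $W\to0$ at infinity, \eqref{hardy} shows that $-\Delta$ has no essential spectrum below $\rho^2$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{Cor}]
On $\mathbb H^n$, for $r\ge1$, we have $\Delta r=2\rho+O(e^{-2r})$, and $G$ is comparable to $e^{-2\rho r}$. So \eqref{hyp} holds. The same argument works on the other rank one symmetric spaces.
\end{proof}

The last proof is the construction of \cite{JL}, with a different one-dimensional input.

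\begin{proof}[\bf Proof of Theorem \ref{Thmsharp}]
There is a smooth real $Q$ with $|Q(r)|\le C(1+r)^{-1/2}$ such that $-d^2/dr^2+Q$ on the half-line has no absolutely continuous spectrum. Almost every realization of the critically decaying random potential of \cite{KLS} has this property; see \cite[Theorem 2.2]{DenK}. The property is preserved when we add an integrable potential or impose a Dirichlet condition at a point, since these changes perturb the resolvent by a trace class operator. So we may assume that $Q=0$ on $[0,R]$ and $|Q|\le CR^{-1/2}$, with $R$ as large as we wish.

Let $y=0$ on $[0,R]$, and for $r\ge R$ let $y$ solve
\[
\rho y'+2\rho^2y\coth r+\rho^2y^2=Q .
\]
As long as $|y|\le1$, we have $|y|'\le-\rho|y|+|Q|/\rho$. For large $R$ the solution is therefore global, and
\[
|y|+|y'|\le C\min\big(R^{-1/2},(1+r)^{-1/2}\big).
\]
Put $f(r)=\sinh r\,\exp\int_0^ry$ and $g=dr^2+f^2g_{S^{n-1}}$. This metric is hyperbolic for $r\le R$, and $f^{-2}=O(e^{-r})$ for $r\ge R$. Its sectional curvatures lie between
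\[
-\frac{f''}f=-1-y'-2y\coth r-y^2
\]
and
\[
\frac{1-f'^2}{f^2}=-1+\frac1{f^2}-\frac1{\sinh^2r}-2y\coth r-y^2 .
\]
So \eqref{pinch} and (1) hold when $R$ is large.

Let $\lambda_j$ be the eigenvalues of the Laplacian of $S^{n-1}$. Separation of variables writes $-\Delta$ as a direct sum of the operators
\[
-\frac{d^2}{dr^2}+\frac{(f^\rho)''}{f^\rho}+\frac{\lambda_j}{f^2}=-\frac{d^2}{dr^2}+\rho^2+Q+\frac{\rho(\rho-1)}{\sinh^2r}+\frac{\lambda_j}{f^2}.
\]
Decouple each of them by a Dirichlet condition at $r=1$. The part on $(0,1)$ has discrete spectrum. On $(1,\infty)$ the last two terms are integrable. Hence none of these operators has absolutely continuous spectrum.
\end{proof}

\end{document}
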